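\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sym}[2]{\Big(\frac{#1}{#2}\Big)}

\title{Additive twists of Gauss sums of arbitrary order}
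\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gauss sums attached to the $n$-th power residue symbol of a number field containing the $n$-th roots of unity. For every $n\geq 3$, we show that they cancel against all additive characters, with a power saving that is uniform in the frequency. This holds both over integral moduli and over prime moduli, and gives analogues of the estimates of Wilton and Vinogradov for Kubota's Dirichlet series, whose degree $n-1$ is arbitrarily large. It follows that the Kummer classes of three primes subject to a linear equation are independent and equidistributed. The proofs are unconditional, and do not use the analytic continuation of metaplectic Eisenstein series.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 3$, and let $K$ be a number field containing the group $\mu_n$ of $n$-th roots of unity, with ring of integers $\cO$ and discriminant $D_K$. Fix an embedding of $\mu_n$ in $\C^\times$, and put $e_K(x):=e^{2\pi i\operatorname{Tr}x}$. For $c\in\cO$ prime to $nD_K$, the \textit{Gauss sum of order $n$} and its normalization are
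\[
g(c):=\sum_{x\bmod c}\sym{x}{c}e_K\Big(\frac xc\Big),\qquad \tg(c):=\frac{g(c)}{\N(c)^{1/2}},
\]
where $(\frac{\cdot}{c})$ is the $n$-th power residue symbol. At a prime $\pi$, the number $\tg(\pi)$ lies on the unit circle, and its $n$-th power is given explicitly by a Hecke character. The question of which root occurs goes back to Kummer.

Heath-Brown and Patterson \cite{HBP} showed that the cubic sums $\tg(\pi)$ are equidistributed, and Patterson \cite{Pat87} extended this to every order. Stronger bounds were obtained by Heath-Brown \cite{HB} for $n=3$, and by David, Dunn, Hamieh and Lin \cite{DDHL} for $n=4$. The bias predicted by Patterson in the cubic case was established by Dunn and Radziwi\l\l\ \cite{DR} under the Generalized Riemann Hypothesis, and an unconditional proof has been announced in \cite{OAI1}. The automorphic input in this subject is Kubota's Dirichlet series $\sum_c g(c)\N(c)^{-s}$, a Fourier coefficient of an Eisenstein series on the $n$-fold cover of $\mathrm{SL}_2$. It is well suited to twists of $g(c)$ by multiplicative characters.

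Additive questions require instead a bound for the twists by $e_K(\theta c)$ that is uniform in $\theta$. For the coefficients of a Dirichlet series of high degree, a power saving of this kind is a well-known problem. Wilton \cite{Wil} obtained square-root cancellation in degree two, and Miller \cite{Mil} obtained the exponent $\frac34$ in degree three. For cusp forms of arbitrary degree, the known savings are logarithmic \cite{JLW}.

Kubota's series has $n-1$ gamma factors at each infinite place, so its degree over $K$ is $n-1$. Over the Eisenstein field, Wilton's argument applies to the cubic sums, since they are coefficients of the cubic theta function \cite{Pat77}. In degree $n-1$, however, Dirichlet approximation followed by a functional equation leads to the exponent $\frac{n-1}{4}$, which is trivial once $n\geq5$. To our knowledge, no uniform power saving was known for these orders, even without restricting the moduli to be prime.

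In this paper, we solve this problem for Gauss sums of every order, over every number field on which they are defined.

\subsection{Statement of the main results}

Let $d:=[K:\Q]$ and $K_\infty:=K\otimes\R\cong\C^{d/2}$. By a \textit{weight} we mean a smooth function with compact support in $K_\infty^\times$. Throughout, $T\geq 2$ and
\[
X:=T^d,
\]
so that $W(c/T)$ is supported on $O(X)$ integers $c$, all of norm $\asymp X$. The letter $\pi$ denotes a generator of a prime ideal not dividing $nD_K$.

Our main theorem concerns prime moduli.

\begin{theorem}\label{thm-primes}
Let $n\geq3$, and let $W$ be a weight. Then
\[
\sup_{\theta\in K_\infty}\Big|\sum_{\pi}\tg(\pi)e_K(\theta\pi)W\Big(\frac\pi T\Big)\Big|\ll_{K,W} X^{1-\frac1{750n}}.
\]
\end{theorem}

The main step towards it is the corresponding bound over integers.

\begin{theorem}\label{thm-integers}
Let $n\geq 3$, and put
\[
\eta:=\frac{n-2}{2n(2n-1)}.
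\]
There is an integer $F\geq1$, divisible by $nD_K$ and depending only on $K$ and $n$, such that for every weight $W$ and every $\eps>0$,
\[
\sup_{\theta\in K_\infty}\Big|\sum_{c\equiv1\bmod F}\tg(c)e_K(\theta c)W\Big(\frac cT\Big)\Big|\ll_{K,W,\eps}X^{1-\eta+\eps}.
\]
\end{theorem}

To state an application, put $n_0:=n/\gcd(n,2)$. We call a finite union of arcs of the unit circle a \textit{Kummer class} if, up to endpoints, it is a fundamental domain for rotation by $\mu_{n_0}$. Kummer's three classes for $n=3$ are examples. Given weights $W_1,W_2,W_3$, non-zero $\lambda_1,\lambda_2,\lambda_3\in\cO$ and $\nu\in\cO$, let
\[
\mathcal R(\nu):=\sum_{\lambda_1\pi_1+\lambda_2\pi_2+\lambda_3\pi_3=\nu}\ \prod_{i=1}^3W_i\Big(\frac{\pi_i}{T}\Big).
\]
Let $\mathcal R(\nu;C_1,C_2,C_3)$ be the same sum, restricted by the conditions $\tg(\pi_i)\in C_i$.

\begin{corollary}\label{cor-goldbach}
There is $\delta=\delta(K,n)>0$ such that, for any Kummer classes $C_1,C_2,C_3$,
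\[
\mathcal R(\nu;C_1,C_2,C_3)=\frac{\mathcal R(\nu)}{n_0^3}+O(X^{2-\delta}),
\]
uniformly in $\nu$ and the $\lambda_i$.
\end{corollary}

For fixed coefficients and non-negative weights, $\mathcal R(\nu)$ has order $X^2/(\log X)^3$ in the absence of local obstructions; see Mitsui \cite{Mit} for the Goldbach problem in number fields and Kai \cite{Kai} for general linear patterns. The corollary thus applies to sums of three primes and to three-term progressions of primes.

We have not optimized the exponents, and we treat only linear phases. Note also that $g(\pi)$ is formed with the additive character of $K$. At a prime of degree one, it differs from the Gauss sum of the associated Dirichlet character by a root of unity, and we make no claim about the latter sum.

\subsection{Sketch of proof of Theorems \ref{thm-primes} and \ref{thm-integers}}

Write $A(c):=e_K(\theta c)W(c/T)$. We place the sum of Theorem \ref{thm-integers} in the family
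\begin{equation}\label{def-S}
S(h):=\sum_{c\equiv1\bmod F}A(c)g(h,c),\qquad g(h,c):=\sum_{x\bmod c}\sym xc e_K\Big(\frac{hx}{c}\Big),
\end{equation}
indexed by $h\in\cO$. If $k$ is a large prime, then $S(k^n)$ is close to $S(1)$. A mean square over $H$ values of $h$ therefore contains about $H^{1/n}$ copies of $|S(1)|^2$. Li \cite{Li} uses this device with squares of primes, and we recall it with sixth powers from \cite{OAI2}.

Poisson summation in $h$ cancels the Gauss sums, as in the work on large sieve inequalities \cite{HB,BGL,dF} and in \cite{DR}. The mean square becomes, roughly,
\begin{equation}\label{sketch}
H\sum_{\N(m)\ll X^2/H}\ \sum_{(c_1,c_2)=1}A(c_1)\overline{A(c_2)}\sym{c_1}{m}\overline{\sym{c_2}{m}}.
\end{equation}
Take $H$ a little smaller than $X$. The sums over $c_1$ and $c_2$ are then almost complete, so the P\'olya--Vinogradov method is nearly sharp, and it is insensitive to $\theta$. The difficulty is the condition $(c_1,c_2)=1$. Removing it by M\"obius inversion creates shorter sums, on which this method loses far more than the factor $H^{1/n}$ that we can afford.

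We show that the missing pairs can be added by positivity. The expression \eqref{sketch} is one term in a sum of non-negative integrals, indexed by the orbits of a congruence subgroup of $\mathrm{SL}_2(\cO)$ on $\cO^2$. When all the orbits are included, $(c_1,c_2)$ runs over a full lattice. This is a variant of the Rankin--Selberg unfolding for metaplectic forms, for which see \cite{CFH,DDH}. It needs only Kubota's theorem that the residue symbol defines a character of the congruence subgroup.

We pass to primes with Vaughan's identity and the twisted multiplicativity of $g(c)$, following \cite{HBP}. As in \cite{DDFW}, the identity is applied to a smoothed sum. Theorem \ref{thm-integers} bounds the Type~I sums at once. In the Type~II sums the phase $e_K(\theta ab)$ does not separate, so we use Burgess's method \cite{Bur} in place of a large sieve.

\subsection{Structure of the paper}

Section \ref{sec-background} collects facts about residue symbols and Gauss sums. In Section \ref{sec-main}, we state two propositions and deduce the main results from them. Section \ref{sec-vaughan} treats the Type~I and Type~II sums. The mean square of $S(h)$ is bounded in Section \ref{sec-mean}, and Section \ref{sec-burgess} proves the character sum estimate needed for the Type~II sums. These last two sections rely only on Section \ref{sec-background}.

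\section{Power residue symbols and Gauss sums}\label{sec-background}

Implied constants may depend on $K$, $n$ and $\eps$. They depend on a weight only through a compact set containing its support and through bounds for finitely many derivatives. We may assume that $T$ is large.

\subsection{Lattices}

Let $\|x\|$ be the largest absolute value of a coordinate of $x\in K_\infty$. A non-zero element of a fractional ideal $\fa$ has $\|x\|\geq\N(\fa)^{1/d}$. Hence, for all $z\in K_\infty$ and $R>0$,
\begin{equation}\label{count}
\#\{x\in\fa:\|x-z\|\leq R\}\ll1+\frac{R^d}{\N(\fa)},\qquad
\#\{x\in\fa:0<\|x\|\leq R\}\ll\frac{R^d}{\N(\fa)}.
\end{equation}
By the unit theorem, every principal ideal has a \textit{balanced} generator, whose coordinates all have the same order of magnitude. Moreover, an integral ideal has $O((\log 2R)^d)$ generators with $\|x\|\leq R$, for $R\geq1$. By the prime ideal theorem, there are $\asymp Z/\log Z$ principal prime ideals with norm in $[Z,2Z]$ when $Z$ is large, and every reduced residue class contains prime elements.

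Give $K_\infty/\cO$ volume $1$, put $\widehat\phi(y):=\int\phi(x)e_K(-xy)\dd x$, and let $\fd$ be the different. The additive characters modulo an ideal $\fq$ are the maps $x\mapsto e_K(xy)$ with $y\in(\fq\fd)^{-1}/\fd^{-1}$, and Poisson summation reads
\begin{equation}\label{poisson}
\sum_{a\equiv x\bmod\fq}\phi(a)=\frac1{\N(\fq)}\sum_{y\in(\fq\fd)^{-1}}\widehat\phi(y)e_K(xy).
\end{equation}
It follows from \eqref{count} that, uniformly in $\theta$,
\begin{equation}\label{dual-count}
\sum_{y\in(\fq\fd)^{-1}}(1+R\|y-\theta\|)^{-d-1}\ll1+\frac{\N(\fq)}{R^d}.
\end{equation}

\subsection{The power residue symbol}

For a prime ideal $\fp\nmid n$, the symbol $(\frac x\fp)$ is the element of $\mu_n\cup\{0\}$ congruent to $x^{(\N(\fp)-1)/n}$ modulo $\fp$. It is a character of exact order $n$, and it is extended multiplicatively in the lower entry.

Let $L$ be a positive multiple of $nD_K$, and let $\Omega_L$ be the finite group $\prod_{\fp\mid L}K_\fp^\times/K_\fp^{\times n}$. Suppose that the parts $\fa,\fb$ prime to $L$ of the ideals generated by $a,b\in K^\times$ are integral and coprime. Since $K$ has no real place, the product formula for the Hilbert symbol \cite[Ch.~VI, \S8]{Neu} gives
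\begin{equation}\label{reciprocity}
\sym b\fa=\omega_L(a,b)\sym a\fb,
\end{equation}
where $\omega_L:\Omega_L\times\Omega_L\to\mu_n$ is bimultiplicative.

Let $\Gamma(F)$ be the principal congruence subgroup of level $F$ in $\mathrm{SL}_2(\cO)$. We need the following theorem of Kubota \cite{Kub}; see also \cite[\S\S3, 6]{BMS}.

\begin{lemma}[Kubota]\label{kubota}
There is an integer $F_0$, divisible by $n$, such that for every multiple $F$ of $F_0$ the map
\[
\kappa:\begin{pmatrix}a&*\\ m&*\end{pmatrix}\longmapsto\sym ma
\]
is a homomorphism from $\Gamma(F)$ to $\mu_n$. Here the symbol is $1$ if $a$ is a unit.
\end{lemma}

We fix $F$ divisible by $F_0n^3D_K$. By Hensel's lemma, every $a\equiv1\bmod F$ is trivial in $\Omega_F$. So for such $a$ and for $m\neq0$ prime to $a$, \eqref{reciprocity} becomes
\begin{equation}\label{flip}
\sym ma=\prod_{\fp\nmid F}\sym a\fp^{v_\fp(m)}.
\end{equation}

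\subsection{Gauss sums}

For $y\in K$ we have $e_K(y)=\prod_\fp e_\fp(y)$, where $e_\fp$ is an additive character of $K_\fp$ that is trivial on $\cO_\fp$. If $\fp\nmid D_K$, it is non-trivial on $\fp^{-1}\cO_\fp$. By the Chinese Remainder Theorem,
\begin{equation}\label{local}
g(h,c)=\prod_{\fp^j\parallel c}\ \sum_{x\bmod\fp^j}\sym x\fp^je_\fp\Big(\frac{hx}{c}\Big).
\end{equation}
When $\fp\nmid h$, the factor at $\fp$ has absolute value $\N(\fp)^{1/2}$ if $j=1$, and vanishes if $j\geq2$. In particular $|\tg(c)|=\mu^2(c)$. A change of variables shows that $g(k^n,c)=g(c)$ for $(k,c)=1$.

We shall use twisted multiplicativity in a form that allows non-principal factors.

\begin{lemma}\label{twisted}
Let $L$ be a positive multiple of $nD_K$. Let $a,b\in K^\times$ have integral parts $\fa,\fb$ prime to $L$, and suppose that $(ab)=\fa\fb$. Then
\[
\tg(ab)=G_L(a)G_L(b)\,\omega_L(a,b)\sym a\fb^2,
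\]
for a function $G_L$ with $|G_L|\leq1$ that agrees with $\tg$ on the integers prime to $L$.
\end{lemma}

\begin{proof}
For $v_\fp(t)=1$, put $g_\fp(t):=\N(\fp)^{-1/2}\sum_{x\bmod\fp}(\frac x\fp)e_\fp(x/t)$. Then $g_\fp(ut)=(\frac u\fp)g_\fp(t)$ for every $\fp$-adic unit $u$. Define $G_L(a):=\mu^2(\fa)\prod_{\fp\mid\fa}g_\fp(a)$. If $\fa\fb$ is not square-free, both sides of the claimed identity vanish. Otherwise, \eqref{local} gives $\tg(ab)=G_L(a)G_L(b)(\frac b\fa)(\frac a\fb)$, and we apply \eqref{reciprocity}.
\end{proof}

The remaining facts are needed only for Corollary \ref{cor-goldbach}. Let $k\geq1$ with $n\nmid k$, and let $\tg^{(k)}(\pi)$ be the normalized Gauss sum of $(\frac\cdot\pi)^k$. The quotient $\tg(\pi)^k/\tg^{(k)}(\pi)$ is a normalized Jacobi sum. By Weil's theorem \cite{Weil} that Jacobi sums are Hecke characters modulo $n^2$, transferred from $\Q(\mu_n)$ to $K$ by the Hasse--Davenport relation,
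\begin{equation}\label{jacobi}
\tg(\pi)^k=\tg^{(k)}(\pi)\,\epsilon_k(\pi)\,\xi_k(\pi),\qquad \xi_k(x):=\prod_{\sigma:K\to\C}\Big(\frac{\sigma x}{|\sigma x|}\Big)^{\lfloor kt_\sigma/n\rfloor}.
\end{equation}
Here $\epsilon_k(\pi)$ has absolute value $1$ and depends only on $\pi\bmod n^2$. The integer $t_\sigma\in[1,n-1]$ is determined by the restriction of $\sigma$ to $\mu_n$, takes every value prime to $n$, and satisfies $t_{\overline\sigma}=n-t_\sigma$. For $k=n-1$ the exponents are $t_\sigma-1$, so $\xi_{n-1}$ is a non-trivial character of $K_\infty^\times$. Moreover,
\begin{equation}\label{nth-power}
\tg(\pi)^n=\sym{-1}{\pi}\epsilon_{n-1}(\pi)\,\xi_{n-1}(\pi).
\end{equation}

\section{Proof of the main theorems}\label{sec-main}

Our first proposition bounds the mean square of the sums \eqref{def-S}.

\begin{proposition}\label{prop-mean}
Let $1\leq H\leq X$. Then, uniformly in $\theta$,
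\[
\sum_{\substack{h\in\cO\\ \|h\|\leq H^{1/d}}}|S(h)|^2\ll X^\eps\Big(X^{2+\frac2n}H^{1-\frac1n}+\frac{X^4}{H}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-integers}]
Let $H:=X^{1-\frac1{2n-1}}$. Taking balanced generators of distinct prime ideals, we find $\gg H^{1/n}/\log X$ primes $k$ with $\N(k)\asymp H^{1/n}$ and $\|k^n\|\leq H^{1/d}$.

The sums $S(k^n)$ and $S(1)$ differ only in the terms with $k\mid c$. If $k^j\parallel c$, we bound the factor at $k$ in \eqref{local} trivially, and get $|g(k^n,c)|+|g(c)|\ll X^{1/2}\N(k)^{j/2}$. By \eqref{count}, there are $O(X\N(k)^{-j})$ such $c$. Summing over $j\geq1$, we obtain
\[
S(k^n)=S(1)+O\big(X^{\frac32}H^{-\frac1{2n}}\big).
\]
We average over $k$ and use Proposition \ref{prop-mean}. This gives
\[
|S(1)|^2\ll X^{3+\eps}\Big(H^{-\frac1n}+\Big(\frac HX\Big)^{1-\frac2n}+XH^{-1-\frac1n}\Big).
\]
The last two terms in the bracket both equal $X^{-2\eta}$, and the first is smaller. The theorem follows on replacing $W(x)$ by $W(x)\N(x)^{-1/2}$.
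\end{proof}

For the sum over primes, fix integral ideals $\fr$ representing the ideal classes of $K$. For each reduced class $\rho\bmod F$, fix a prime element $b_\rho$ with $\rho b_\rho\equiv1\bmod F$. Let $E$ be the product of $F$, all the $\N(\fr)$ and all the $\N(b_\rho)$. We write $\Lambda$ for the von Mangoldt function on ideals.

\begin{proposition}\label{prop-vaughan}
Let $1\leq U\leq X^{1/3}$. Then, uniformly in $\theta$,
\[
\sum_{(c,E)=1}\Lambda(c)\tg(c)e_K(\theta c)W\Big(\frac cT\Big)\ll X^{1+\eps}\big(U^2X^{-\eta}+U^{-\frac1{36}}\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-primes}]
Apply Proposition \ref{prop-vaughan} with $U=X^{36\eta/73}$ and the weight $W(x)/\log(X\N(x))$. Proper prime powers contribute nothing, because $\tg$ vanishes on them, and no prime dividing $E$ occurs when $T$ is large. The sum over primes is therefore $O(X^{1-\eta/73+\eps})$. This suffices, since $\eta\geq\frac1{10n}$.
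\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-goldbach}]
Let $k\geq1$ with $n_0\nmid k$. Then $(\frac\cdot\pi)^k$ is the residue symbol of order $n'=n/\gcd(n,k)\geq3$, for some embedding of $\mu_{n'}$. We insert \eqref{jacobi}, expand $\epsilon_k$ in additive characters modulo $n^2$, and apply Theorem \ref{thm-primes} in order $n'$ with the weight $\xi_kW$. For some $J=J(K,n)$, we get
\begin{equation}\label{powers}
\sum_\pi\tg(\pi)^ke_K(\theta\pi)W\Big(\frac\pi T\Big)\ll|k|^JX^{1-\frac1{750n}}.
\end{equation}
By conjugation, this also holds for negative $k$ with $n_0\nmid k$.

Let $C$ be a Kummer class. The Fourier coefficients of $\mathbf 1_C-1/n_0$ vanish at the multiples of $n_0$. Convolve this function with a smooth probability density of width $\Delta$. The resulting function $\Phi$ is bounded by $1$, has Fourier coefficients $O((1+\Delta|k|)^{-J-2})$, and agrees with $\mathbf 1_C-1/n_0$ at distance more than $\Delta$ from the endpoints of $C$.

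If $\tg(\pi)$ is within $\Delta$ of an endpoint, then by \eqref{nth-power} the value $\xi_{n-1}(\pi/T)$ is within $O(\Delta)$ of a fixed finite set. As $\xi_{n-1}$ is a non-trivial character and is Lipschitz on compact sets, this happens for $O(X(\Delta+T^{-1}))$ lattice points in the support of the sum. Expanding $\Phi$ and using \eqref{powers}, we deduce that
\[
\sum_\pi\Big(\mathbf 1_C(\tg(\pi))-\frac1{n_0}\Big)e_K(\theta\pi)W\Big(\frac\pi T\Big)\ll\Delta^{-J-1}X^{1-\frac1{750n}}+X(\Delta+T^{-1}).
\]
This is $O(X^{1-\delta})$ when $\Delta$ is a suitable negative power of $X$.

Now put
\[
f_i(\theta):=\sum_{\tg(\pi)\in C_i}e_K(\theta\lambda_i\pi)W_i\Big(\frac\pi T\Big),\qquad f_i^0(\theta):=\frac1{n_0}\sum_\pi e_K(\theta\lambda_i\pi)W_i\Big(\frac\pi T\Big).
\]
We have shown that $\sup|f_i-f_i^0|\ll X^{1-\delta}$. By Parseval's identity, all six functions have $L^2$ norm $O(X^{1/2})$ on $K_\infty/\fd^{-1}$. Hence $f_1f_2f_3-f_1^0f_2^0f_3^0$ has $L^1$ norm $O(X^{2-\delta})$. Its Fourier coefficient at $\nu$ is $\mathcal R(\nu;C_1,C_2,C_3)-n_0^{-3}\mathcal R(\nu)$.
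\end{proof}

\section{Vaughan's identity}\label{sec-vaughan}

We deduce Proposition \ref{prop-vaughan} from Theorem \ref{thm-integers}, beginning with the Type~I sums.

\begin{lemma}\label{typeI}
Uniformly in $\theta$ and in the integral ideal $\fb$,
\[
\sum_{\substack{(c,E)=1\\ \fb\mid c}}\tg(c)e_K(\theta c)W\Big(\frac cT\Big)\ll X^{1-\eta+\eps}.
\]
\end{lemma}

\begin{proof}
The indicator function of $\fb$ is an average of additive characters, so we may take $\fb=\cO$. Restrict $c$ to a class $\rho\bmod F$, and let $b=b_\rho$. Lemma \ref{twisted} with $L=F$ gives
\[
\tg(cb)=\tg(c)\tg(b)\omega_F(c,b)\sym cb^2.
\]
For $(c,E)=1$, the last three factors have absolute value $1$ and depend only on $c\bmod E$. With $c'=cb$, the sum therefore takes the form
\[
\sum_{c'\equiv1\bmod F}f(c')\tg(c')e_K\Big(\frac{\theta c'}{b}\Big)W\Big(\frac{c'}{bT}\Big),
\]
where $f$ is bounded and periodic modulo $bE$. We expand $f$ in $O(1)$ additive characters and apply Theorem \ref{thm-integers}.
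\end{proof}

The Type~II sums rest on the next lemma, which is proved in Section \ref{sec-burgess}.

\begin{lemma}\label{burgess}
Let $\chi$ be a primitive character of $(\cO/\fq)^\times$, extended by zero, where $\fq$ is square-free of norm $Q$. Let $W$ be a weight, let $Y\geq1$, and suppose that $Q\ll Y^2$. Then, uniformly in $\theta$,
\[
\sum_{a\in\cO}\chi(a)e_K(\theta a)W\Big(\frac a{Y^{1/d}}\Big)\ll YQ^{-\frac1{36}+\eps}.
\]
\end{lemma}

\begin{proposition}\label{typeII}
Let $\alpha,\beta$ be functions on ideals bounded by $1$, and let $1\leq B\ll X^{1/2}$. Then, uniformly in $\theta$,
\[
\sum_{(c,E)=1}\tg(c)e_K(\theta c)W\Big(\frac cT\Big)\sum_{\substack{\fa\fb=(c)\\ B<\N(\fb)\leq2B}}\alpha(\fa)\beta(\fb)\ll X^{1+\eps}B^{-\frac1{36}}.
\]
\end{proposition}

\begin{proof}
Only square-free $\fb$ prime to $E$ contribute. Fix the ideal class of $\fb$, and let $\fr$ be the representative of the inverse class. For each $\fb$, choose a balanced generator $b$ of $\fb\fr$, and write $c=ab/E$. Then $a\in E\fr^{-1}\subseteq\cO$, and $\fa=(a/E)\fr$ is determined by $a$.

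Apply Lemma \ref{twisted} to $a/E$ and $b$, with $L=E$, and fix the classes of these two elements in $\Omega_E$. We are left with $O(1)$ sums of the form
\[
\Sigma=\sum_{a\in\cO}\alpha_a\sum_{\fb}\beta_\fb\sym a\fb^2e_K\Big(\frac{\theta ab}{E}\Big)W\Big(\frac{ab}{ET}\Big),\qquad|\alpha_a|,|\beta_\fb|\leq1.
\]
Put $Y:=X/B$. Since $b$ is balanced, the last factor equals $W_\fb(a/Y^{1/d})$, where the weights $W_\fb$ are supported in a fixed compact set and have uniformly bounded derivatives. By the Cauchy--Schwarz inequality,
\[
|\Sigma|^2\ll Y\sum_{\fb_1,\fb_2}\sup_{\theta'}\Big|\sum_{a\in\cO}\sym a{\fb_1}^2\overline{\sym a{\fb_2}}^2e_K(\theta'a)\,(W_{\fb_1}\overline{W_{\fb_2}})\Big(\frac a{Y^{1/d}}\Big)\Big|.
\]

Let $\fe:=(\fb_1,\fb_2)$. Because $n\geq3$, the square of $(\frac\cdot\fp)$ is non-trivial. The product of the symbols is thus a primitive character modulo $\fb_1\fb_2\fe^{-2}$, multiplied by the indicator function of $(a,\fe)=1$. By M\"obius inversion, this indicator is a combination of additive characters whose coefficients have total size $O(X^\eps)$. The modulus has norm at most $4B^2\ll Y^2$, so Lemma \ref{burgess} yields
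\[
|\Sigma|^2\ll X^\eps Y^2\sum_{\N(\fe)\leq2B}\Big(\frac B{\N(\fe)}\Big)^{2-\frac1{18}}\ll X^{2+\eps}B^{-\frac1{18}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-vaughan}]
Let the subscripts $\leq$ and $>$ denote restriction to ideals of norm at most $U$ and greater than $U$. On ideals of norm greater than $U$, Vaughan's identity \cite{Vau} states that
\[
\Lambda=\mu_{\leq}*\log\N-\mu_{\leq}*\Lambda_{\leq}*1+\mu_{>}*(\Lambda_{>}*1).
\]
In the first term, write $\log(\N(c)/\N(\fb))=\log\N(c/T)+\log(X/\N(\fb))$, and absorb the first summand into the weight. The first two terms then produce $O(U^2)$ sums as in Lemma \ref{typeI}, with coefficients $O(\log X)$. They contribute $O(U^2X^{1-\eta+\eps})$.

In the third term, both factors are $O(\log X)$ and are supported on norms greater than $U$. We split both norms into dyadic ranges, and apply Proposition \ref{typeII} with $\fb$ in the smaller range. This contributes $O(X^{1+\eps}U^{-1/36})$.
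\end{proof}

\section{The mean square of the twisted sums}\label{sec-mean}

\subsection{A sum of non-negative integrals}

Let $\Gamma:=\Gamma(F)$. Let $\cV$ be the set of columns $v=\binom am$ with $a\equiv1\bmod F$, $m\equiv0\bmod F$ and $a\cO+m\cO=\cO$. If $ay-xm=1$, then the matrix with columns $v$ and $\binom xy-xv$ lies in $\Gamma$. Hence $\cV$ is the $\Gamma$-orbit of $v_0:=\binom10$. Put $\kappa(v):=(\frac ma)$. By Lemma \ref{kubota},
\begin{equation}\label{equivariance}
\kappa(\gamma v)=\kappa(\gamma)\kappa(v)\qquad(\gamma\in\Gamma,\ v\in\cV).
\end{equation}
For non-zero $m\in F\cO$, let $\mathcal G_m$ be the group of classes $a\in(\cO/Fm\cO)^\times$ with $a\equiv1\bmod F$. By \eqref{flip}, the map $a\mapsto(\frac ma)$ is a character of $\mathcal G_m$.

Fix a smooth, compactly supported $\psi_0\geq0$ on $K_\infty$ with $|\widehat\psi_0(y)|\geq1$ for $\|y\|\leq1$. Put
\[
R:=H^{1/d},\qquad\psi(z):=H\psi_0(Rz),\qquad\Psi(y):=\int_{K_\infty}\psi(y+z)\psi(z)\dd z=H\Psi_0(Ry),
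\]
where $\Psi_0$ is a fixed smooth function of compact support. Recall that $A(c)=e_K(\theta c)W(c/T)$, now for all $c\in\cO$. Note that $A(0)=0$.

Let $w\in\cO^2$ be any non-zero row, not necessarily primitive. Choose a row $w'\in K^2$ such that the matrix with rows $w,w'$ has determinant $1$. For $v\in\cV$ with $wv\neq0$, set $z_w(v):=w'v/wv$. Then
\begin{equation}\label{difference}
z_w(v_1)-z_w(v_2)=\frac{\det(v_2,v_1)}{(wv_1)(wv_2)}.
\end{equation}
Let $u$ be the column with $wu=0$ and $w'u=1$. The stabilizer $\Gamma_w$ of $w$ in $\Gamma$ consists of the matrices $I+tuw$ with $tuw\equiv0\bmod F$. These $t$ form a non-zero fractional ideal $L_w$, and the matrix $I+tuw$ translates $z_w(v)$ by $t$. By \eqref{equivariance}, the locally finite sum
\[
E_w(z):=\sum_{\substack{v\in\cV\\ wv\neq0}}\kappa(v)A(wv)\psi(z_w(v)-z)
\]
has an $L_w$-periodic absolute value. We define
\[
I_w:=\int_{K_\infty/L_w}|E_w(z)|^2\dd z\geq0.
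\]

One of these integrals controls the mean square that we want.

\begin{lemma}\label{bessel}
For $w=(1,0)$, we have
\[
\sum_{\substack{h\in\cO\\ \|h\|\leq R}}|S(h)|^2\ll I_w.
\]
\end{lemma}

\begin{proof}
Take $w'=(0,1)$. Then $L_w=F\cO$, and $\kappa$ is trivial on $\Gamma_w$. Write $v=\binom c{Fx}$, so that $z_w(v)=Fx/c$. Since $(\frac Fc)=1$ by \eqref{flip}, we have $\kappa(v)=(\frac xc)$. For $h\in\cO$, unfolding gives
\[
\int_{K_\infty/F\cO}E_w(z)e_K\Big(\frac{hz}F\Big)\dd z=\widehat\psi\Big(\frac hF\Big)\sum_{c\equiv1\bmod F}A(c)\sum_{x\bmod c}\sym xce_K\Big(\frac{hx}c\Big)=\widehat\psi_0\Big(\frac h{FR}\Big)S(h).
\]
The lemma follows from Bessel's inequality.
\end{proof}

The sum of all the integrals can be written without any coprimality condition on the arguments of $A$.

\begin{lemma}\label{unfolding}
Let $w$ run over representatives of the $\Gamma$-orbits of non-zero rows in $\cO^2$. Then
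\[
\sum_wI_w=\sum_{\substack{m\in F\cO\\ m\neq0}}D(m)+O(HX^2),
\]
where
\[
D(m):=\sum_{a\in\mathcal G_m}\sym ma\sum_{\substack{c_1,c_2\in\cO\setminus\{0\}\\ c_1\equiv ac_2\bmod m}}A(c_1)\overline{A(c_2)}\,\Psi\Big(\frac m{c_1c_2}\Big).
\]
\end{lemma}

\begin{proof}
The group $\Gamma_w$ acts freely on the columns $v$ with $wv\neq0$. Opening the square, unfolding and using \eqref{difference}, we find that $I_w$ is the sum of
\begin{equation}\label{summand}
\kappa(v_1)\overline{\kappa(v_2)}A(wv_1)\overline{A(wv_2)}\,\Psi\Big(\frac{\det(v_2,v_1)}{(wv_1)(wv_2)}\Big)
\end{equation}
over the $\Gamma_w$-orbits of pairs $(v_1,v_2)\in\cV^2$ with $(wv_1)(wv_2)\neq0$. By \eqref{equivariance}, this expression is invariant under
\[
(w,v_1,v_2)\longmapsto(w\gamma^{-1},\gamma v_1,\gamma v_2)\qquad(\gamma\in\Gamma).
\]
Thus $\sum_wI_w$ is the sum of \eqref{summand} over the $\Gamma$-orbits of triples.

We now list these orbits in another way, which also shows that only finitely many contribute. As $\Gamma$ is transitive on $\cV$, we may take $v_2=v_0$. Write $v_1=\binom am$ and $w=(w_1,w_2)$, so that $\det(v_2,v_1)=m$. The stabilizer of $v_0$ acts by
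\[
a\longmapsto a+tm,\qquad w_2\longmapsto w_2-tw_1\qquad(t\in F\cO).
\]

If $m\neq0$, the orbits are represented by $a\in\mathcal G_m$, with $w$ arbitrary. As $w$ runs over $\cO^2$, the pair
\[
(c_1,c_2):=(wv_1,wv_2)=(aw_1+mw_2,\,w_1)
\]
runs once over the solutions of $c_1\equiv ac_2\bmod m$. These orbits contribute $D(m)$.

If $m=0$, then $a$ is a unit, and $w_2$ is taken modulo $Fw_1$. These orbits contribute at most
\[
\Psi(0)\sum_{a\in\cO^\times}\sum_{w_1\in\cO}\N(Fw_1)\,|A(aw_1)A(w_1)|.
\]
Since $W$ has compact support in $K_\infty^\times$, only $O(1)$ units occur, and the sum is $O(HX^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-mean}}

By Lemmas \ref{bessel} and \ref{unfolding}, and since each $I_w$ is non-negative,
\begin{equation}\label{reduction}
\sum_{\|h\|\leq R}|S(h)|^2\ll HX^2+\sum_{m\neq0}|D(m)|.
\end{equation}
Put $M:=X^2/H$. We have $D(m)=0$ unless $\|m\|\ll T^2/R=M^{1/d}$. For such $m$, the functions
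\[
W_m(x_1,x_2):=W(x_1)\overline{W(x_2)}\,\Psi_0\Big(\frac{Rm}{T^2x_1x_2}\Big)
\]
are supported in a fixed compact set and have uniformly bounded derivatives. We detect the congruence in $D(m)$ with additive characters, and apply Poisson summation in $c_1$ and $c_2$. This gives
\begin{equation}\label{dual}
D(m)=\frac{HX^2}{\N(m)}\sum_{y_1,y_2\in(m\fd)^{-1}}\widehat W_m\big(T(y_1-\theta),-T(y_2-\theta)\big)\sum_{\substack{a\in\mathcal G_m\\ ay_1\equiv y_2\bmod\fd^{-1}}}\sym ma.
\end{equation}

Let $\fq\mid m$ be the annihilator of $y_1$ in $K/\fd^{-1}$. If the inner sum is not empty, then $y_1,y_2\in(\fq\fd)^{-1}$, and $a$ runs over a coset of the subgroup
\[
\{a\in\mathcal G_m:a\equiv1\bmod\fq\},
\]
which has $O(\N(m)/\N(\fq))$ elements. The sum vanishes unless the character is trivial on this subgroup. For each $\fp\mid m$ with $\fp\nmid F\fq$, the subgroup contains the whole $\fp$-component of $\mathcal G_m$. By \eqref{flip}, the character restricts there to $(\frac\cdot\fp)^{v_\fp(m)}$. So a non-zero term requires $n\mid v_\fp(m)$ for all such $\fp$, and hence
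\begin{equation}\label{shape}
(m)=\fq\,\mathfrak s\,\mathfrak t^n,
\end{equation}
with integral ideals $\mathfrak s,\mathfrak t$ such that every prime factor of $\mathfrak s$ divides $F\fq$.

The decay of $\widehat W_m$ and \eqref{dual-count} now turn \eqref{dual} into
\[
D(m)\ll HX^2\sum_{\fq}\frac1{\N(\fq)}\Big(1+\frac{\N(\fq)}X\Big)^2,
\]
where $\fq$ runs over the ideals for which \eqref{shape} is soluble. This bound no longer involves $\theta$.

Fix $\fq$ with $\N(\fq)\ll M$. The number of $m$ with $\|m\|\ll M^{1/d}$ that satisfy \eqref{shape} is
\[
\ll X^\eps\sum_{\mathfrak s}\Big(\frac M{\N(\fq\mathfrak s)}\Big)^{\frac1n}=X^\eps\Big(\frac M{\N(\fq)}\Big)^{\frac1n}\prod_{\fp\mid F\fq}\big(1-\N(\fp)^{-\frac1n}\big)^{-1}\ll X^{2\eps}\Big(\frac M{\N(\fq)}\Big)^{\frac1n}.
\]
After renaming $\eps$, we conclude that
\[
\sum_{m\neq0}|D(m)|\ll HX^{2+\eps}\sum_{\N(\fq)\ll M}\Big(\frac M{\N(\fq)}\Big)^{\frac1n}\Big(\frac1{\N(\fq)}+\frac{\N(\fq)}{X^2}\Big)\ll HX^\eps\big(X^2M^{\frac1n}+M^2\big).
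\]
Together with \eqref{reduction} and $M=X^2/H$, this proves the proposition.\qed

\section{Mixed character sums}\label{sec-burgess}

It remains to prove Lemma \ref{burgess}. We use Burgess's shifts \cite{Bur}, and handle the additive character by sorting its frequencies into small balls, as in Chang's work on mixed sums \cite{Cha}.

\begin{proof}[Proof of Lemma \ref{burgess}]
Call the sum $\Sigma$. Since $\chi$ is primitive, its Gauss sums have absolute value at most $Q^{1/2}$. So \eqref{poisson} and \eqref{dual-count} give $\Sigma\ll YQ^{-1/2}(1+Q/Y)$, which suffices when $Q\leq Y$. We may thus suppose that $Q>Y$ and that $Q$ is large. Put
\[
V:=Q^{1/6},\qquad Z:=Y/V\gg Q^{1/3}.
\]

Take one balanced generator $u$ of each principal prime ideal that has norm in $[Z,2Z]$ and does not divide $\fq$. There are $\gg Z/\log Q$ of them. The torus $K_\infty/\fd^{-1}$ is covered by $O(V)$ balls of radius $V^{-1/d}$. Hence there are a point $\theta_0$ and a set $\cU$ of these primes, with $\#\cU\gg Z/(V\log Q)$, such that
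\[
\theta u\equiv\theta_0+\xi_u\bmod\fd^{-1},\qquad\|\xi_u\|\leq V^{-1/d}\qquad(u\in\cU).
\]
In particular,
\begin{equation}\label{size-P}
P:=Y\cdot\#\cU\gg\frac{Y^2}{V^2\log Q}\gg\frac{Q^{2/3}}{\log Q}.
\end{equation}

Replace $a$ by $a+uv$ in $\Sigma$, and sum over $u\in\cU$ and over the $v\in\cO$ with $\|v\|\leq V^{1/d}$. Writing $\overline u$ for the inverse of $u$ modulo $\fq$, we get
\[
\#\cU\cdot V|\Sigma|\ll\sum_{\|a\|\ll Y^{1/d}}\ \sum_{u\in\cU}\Big|\sum_v\chi(a\overline u+v)e_K(\theta_0v)\,\phi_{a,u}\Big(\frac v{V^{1/d}}\Big)\Big|,
\]
where
\[
\phi_{a,u}(z):=\phi_0(z)\,e_K(\xi_uV^{1/d}z)\,W\Big(\frac{a+uV^{1/d}z}{Y^{1/d}}\Big),
\]
and $\phi_0$ is a fixed bump function equal to $1$ for $\|z\|\leq1$. The derivatives of $\phi_{a,u}$ are bounded uniformly in $a$ and $u$, so $\widehat\phi_{a,u}(y)\ll(1+\|y\|)^{-d-1}$. By Fourier inversion, there are numbers $\omega_v$ of absolute value $1$, independent of $a$ and $u$, such that
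\begin{equation}\label{shifted}
\#\cU\cdot V|\Sigma|\ll\sum_{x\bmod\fq}r(x)|f(x)|,\qquad f(x):=\sum_v\omega_v\chi(x+v).
\end{equation}
Here $r(x)$ counts the pairs $(a,u)$ with $\|a\|\ll Y^{1/d}$ and $a\overline u\equiv x\bmod\fq$.

Clearly $\sum_xr(x)\ll P$. The sum $\sum_xr(x)^2$ counts the solutions of $a_1u_2\equiv a_2u_1\bmod\fq$. Since $Q>Y$, those with $u_1=u_2$ number $O(P)$. For fixed $u_1\neq u_2$, the element $a_1u_2-a_2u_1\in\fq$ takes $O(1+YZ/Q)$ values, by \eqref{count}. Each value determines $a_1$ modulo $u_1$, and so gives $O(Y/Z)$ solutions. As $\#\cU\ll Z$, we obtain
\begin{equation}\label{energy}
\sum_xr(x)^2\ll P+\frac{P^2}Q.
\end{equation}

Next, we expand $\sum_x|f(x)|^6$ as a sum over $(v_1,\dots,v_6)$. There are $O(V^3)$ tuples in which every entry is repeated, and each contributes at most $Q$. In any other tuple, some $v_i$ differs from all the other entries. The complete sum over $x$ factors over the primes $\fp\mid\fq$, and $\chi$ is non-trivial at each of them.

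We use Weil's bound \cite[Ch.~11]{IK}: if a character of $(\cO/\fp)^\times$ has order $\ell>1$, and a polynomial with $s$ distinct roots is not a constant times an $\ell$-th power, then the associated complete sum is at most $(s-1)\N(\fp)^{1/2}$ in absolute value. The factor at $\fp$ is therefore at most $5\N(\fp)^{1/2}$, unless $\fp$ divides $v_i-v_j$ for some $j\neq i$, in which case it is at most $\N(\fp)$. So the tuple contributes
\[
\ll Q^{\frac12+\eps}\prod_{j\neq i}\N\big((\fq,v_i-v_j)\big).
\]
By \eqref{count}, the sum of $\N((\fq,v))$ over $0<\|v\|\leq2V^{1/d}$ is $O(VQ^\eps)$. Since $V^3=Q^{1/2}$, it follows that
\begin{equation}\label{sixth}
\sum_x|f(x)|^6\ll QV^3+Q^{\frac12+\eps}V^6\ll Q^{\frac12+\eps}V^6.
\end{equation}

Finally, H\"older's inequality gives $(\sum r|f|)^6\leq(\sum r)^4(\sum r^2)(\sum|f|^6)$. Combining it with \eqref{size-P}--\eqref{sixth}, we find
\[
\Big(\frac{|\Sigma|}Y\Big)^6\ll\Big(\frac1P+\frac1Q\Big)Q^{\frac12+\eps}\ll Q^{-\frac16+2\eps},
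\]
which is the required estimate.
\end{proof}

\end{document}
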